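\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\sO}{\mathcal O}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\cT}{\mathcal T}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nil}{Nil}

\title{Hard Lefschetz Theorem for Convergent Isocrystals\\ without Frobenius Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the hard Lefschetz theorem for every semisimple convergent isocrystal on a smooth projective variety defined over a finite field. No Frobenius structure is assumed. The main tool is a density theorem for Frobenius-periodic points in the moduli space of isocrystals on a curve.
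\end{abstract}

\section*{Introduction.}

\subsection{The hard Lefschetz theorem with coefficients.}

Carlos Simpson \cite{Si1} proved the hard Lefschetz theorem for all semisimple local systems on a complex projective manifold. On a smooth projective variety in characteristic $p$, the $p$-adic counterparts of local systems are the convergent isocrystals. For them the theorem is available when there are weights. Katz and Messing \cite{KM} treated constant coefficients, and Caro \cite{Ca} treated pure coefficients over a finite field, using the theory of weights of Abe and Caro \cite{AC}. A general convergent isocrystal has no Frobenius structure, and hence no weights. Simpson's theorem is of no help either, unless the variety lifts to characteristic zero.

In this article we remove the Frobenius structure. Let $X$ be a smooth projective variety of dimension $d$ over a finite field $\Fq$, let $\eta$ be the class of an ample line bundle, and let $k$ be any perfect extension of $\Fq$. We prove (Corollary \ref{cor:HL}) that, for every semisimple convergent isocrystal $E$ on $X_k$ and every $i\ge0$, the map
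\[
\eta^i\colon H^{d-i}(X_k,E)\longrightarrow H^{d+i}(X_k,E)
\]
is an isomorphism. In fact, an absolutely simple $E$ has the same Betti numbers, and the same ranks of Lefschetz maps, as some pure $F$-isocrystal over a finite field (Theorem \ref{thm:main}). We do not treat non-convergent isocrystals, nor varieties that are not defined over a finite field.

Section 1 introduces a class of rigid analytic dynamical systems. Section 2 contains local results on plurisubharmonic functions. In Section 3 we show that periodic points are dense in the Zariski closure of every two-sided orbit. Section 4 constructs the moduli spaces to which this applies, and Section 5 deduces the hard Lefschetz theorem.

\subsection{Density of periodic points.}

The idea of proving hard Lefschetz by finding a Frobenius-periodic point in the locus where it fails is due to Drinfeld \cite{Dr}. Esnault and Kerz carried it out for $\ell$-adic local systems of rank one in characteristic $p$ \cite{EK1}, and conjectured the density needed in higher rank \cite{EK2}. Theorem \ref{thm:density} and Proposition \ref{prop:curve} give a $p$-adic analogue of that conjecture in every rank.

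Moduli of isocrystals on liftable varieties were constructed by Oh and Shimizu \cite{OS} and by Abe and Yu \cite{AY}. Abe and Yu show that Frobenius pullback is an \'etale self-map of the tube of the nilpotent cone, with nondegenerate periodic points, and they count these points. We use their results for curves. For a variety that need not lift, we show that its isocrystals form a closed analytic subset of the moduli space of a suitable curve.

The main difficulty is that a Frobenius orbit need not be recurrent, so that it may accumulate only where the cohomology jumps. We therefore argue in two steps. First, potential theory produces other orbits, in the same Zariski closure, which spend a definite proportion of their time away from a given hypersurface. Second, a trace argument shows that such a hypersurface cannot contain all periodic points.

\subsection{Conventions.}

Ground fields and coefficient fields are complete, discretely valued, and of mixed characteristic $(0,p)$. For such a field $K$, we write $O$ for its ring of integers and $\pi$ for a uniformizer. A subscript $0$ on a formal scheme denotes its special fibre. Rigid spaces are separated and are viewed as Berkovich spaces. A \emph{divisorial point} is a Shilov point of an affinoid subdomain. In Sections 1--3, the letters $C$ and $c$ denote positive constants which may change from line to line.

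\section{Attracting Systems.}

\subsection{Definition.}

\begin{definition}\label{def:system}
Let $\mathfrak U$ be an admissible formal $O$-scheme with a proper morphism $\beta$ from $\mathfrak U_0$ to an affine space, and with a line bundle which is ample on $\mathfrak U_0$. Let $U$ and $L$ be the generic fibres, and let $f\colon U\to U$ be an open immersion. We call $(U,f,L)$ an \emph{attracting system} if the following hold:

(a) $f(U)$ lies in the tube of $\beta^{-1}(0)$;

(b) $f^*L\simeq L^q\otimes L_0$ for an integer $q\geq2$, where $L_0$ extends to a line bundle on $\mathfrak U$ which is trivial modulo $\pi$.

The system is \emph{nondegenerate} if the fixed scheme of every $f^n$, $n\ge1$, is finite \'etale over $K$. $\square$
\end{definition}

These notions are stable under products of systems with the same $q$. Since $\beta^{-1}(0)$ is proper, its tube has no boundary. We put $N_n=f^{n*}L\otimes L^{-1}$ and $N=N_1$.

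\begin{lemma}\label{lem:ample}
{\rm (i)} For $n\geq1$, a coherent sheaf $\mathcal F$ on $U$ and $k\gg0$, the sheaves $\mathcal F\otimes L^k$ and $\mathcal F\otimes N_n^k$ are globally generated and have no higher cohomology.

{\rm (ii)} After $L$ is replaced by a power, its model is generated by sections $t_0,\dots,t_h$ which define an immersion $U\to\mathbb P^h$ and satisfy $f^{n*}t_i\in\sum_jt_jH^0(N_n)$ for all $n$.
\end{lemma}

\begin{proof}
By Serre's theorem and reduction modulo $\pi$, assertion (i) holds for any line bundle a power of which has an ample model whose special fibre is proper over an affine scheme. This applies to $L$, and to $N$ by (b). It remains true after tensoring with a globally generated bundle, as one sees by taking the closure of the graph of the associated map. Hence it applies to $N_n=\bigotimes_{j<n}f^{j*}N$.

For (ii), start with generating sections which define an immersion. For $e\gg0$ we have $H^i(L^{-i}\otimes N^e)=0$ for all $i>0$. By Castelnuovo--Mumford regularity, $H^0(f^*L^e)$ is then generated by $H^0(N^e)$ and the monomials of degree $e$. Replacing $L$ by $L^e$ gives the case $n=1$, and the other cases follow by iteration.
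\end{proof}

We always assume (ii), and we give $L$ the metric of its model.

\subsection{Monge--Amp\`ere measures.}\label{ss:MA}

Let $Z$ be the normalization of an irreducible closed analytic subset of $U$ of dimension $d$, and let $\mathfrak Z$ be the normalization of $\mathfrak U$ in $Z$. Fix a generic point $\zeta$ of $\Spec H^0(\mathfrak Z_0,\sO)$. Let $b$ be the dimension of its closure, and put $m=d-b$. On every admissible blow-up of $\mathfrak Z$, the fibre over $\zeta$ is proper of pure dimension $m$.

We use the construction of Chambert-Loir \cite{CL} on these fibres. A \emph{form} is a real linear combination of line bundles on a normal admissible blow-up. A vertical Cartier divisor defines a \emph{model function} $\varphi$ on $Z$ and a form $dd^c\varphi$. Forms $\theta_1,\dots,\theta_m$ define a measure
\[
\theta_1\cdots\theta_m=\sum_\Gamma \operatorname{mult}(\Gamma)\,\deg(\theta_1\cdots\theta_m|\Gamma_\zeta)\,\delta_\Gamma .
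\]
Here $\Gamma$ runs through the components of the special fibre which meet the fibre over $\zeta$, and $\delta_\Gamma$ is the Dirac mass at the corresponding divisorial point.

This measure does not depend on the blow-up, by the projection formula. It is positive if the $\theta_i$ are nef. The number $\int\varphi\,dd^c\varphi'\,\theta_2\cdots\theta_m$ is symmetric in $\varphi$ and $\varphi'$, since it is the degree over $\zeta$ of the derived intersection of the two divisors.

Let $\omega$ be the form of the model of $L$. If $s\in H^0(Z,L^j)$ and $\rho\in\log|K^\times|$, then $v=\max(\log|s|,-\rho)$ is a model function and $j\omega+dd^cv$ is nef. We need the following version of the Chern--Levine--Nirenberg inequality.

\begin{lemma}\label{lem:CLN}
If $\theta$, $\theta'=\theta+dd^c\varphi$ and $A\theta+dd^cv$ are nef, with $A\geq0$, then
\[
\Big|\int v\,(\theta'^m-\theta^m)\Big|\le 2mA\,\sup|\varphi|\int\theta^m .
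\]
\end{lemma}

\begin{proof}
The integral equals $\sum_{i<m}\int\varphi\,dd^cv\,\theta^i\theta'^{m-1-i}$. Write $dd^cv=(A\theta+dd^cv)-A\theta$. Each of the two parts gives a positive measure of mass $A\int\theta^m$.
\end{proof}

The measures have finite support. Hence the lemma also applies to $v=\log|s|$ for $s\neq0$, by truncation.

\section{Plurisubharmonic Functions --- Local Results.}

\subsection{Harnack's inequality.}

In this section, $Z$ is a normal quasi-compact rigid space of pure dimension $d$, and $\Omega\subset Z$ is a connected open subset without boundary.

\begin{definition}
Consider the pointwise limits on $Z$ of nets $T^{-1}\log|s_T|$ with $T\to\infty$, where all the $s_T$ in a net are sections of one line bundle with a model metric. We let $\mathcal P(Z)$ denote the set of functions $Z\to[-\infty,\infty)$ which are bounded above and lie in the closure of the set of these limits for pointwise convergence. $\square$
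\end{definition}

The set $\mathcal P(Z)$ is stable under adding constants, multiplying by positive numbers, and pulling back by endomorphisms of $Z$. Its non-positive elements form a compact set. On an affinoid, each of its elements attains its supremum at a Shilov point.

A \emph{chart} is the tube of a closed point in the reduction of an affinoid subdomain $V$. Its ring $R$ is the completion of $\sO(V)^\circ$ at that point; this is a normal complete local domain. The charts contained in $\Omega$ cover $\Omega$.

On a chart, a non-positive $\psi\in\mathcal P(Z)$ is a limit of functions $T^{-1}\log|\fa_T|$, where $T\to\infty$ and the $\fa_T$ are ideals of $R$. To see this, pair the sections with generators of the dual bundle on $V$, and rescale using the values on the Shilov boundary of $V$.

\begin{lemma}\label{lem:harnack}
For divisorial points $\xi,\xi'\in\Omega$ there exists $C$ such that $\psi(\xi')\ge C\psi(\xi)$ for all non-positive $\psi\in\mathcal P(Z)$.
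\end{lemma}

\begin{proof}
Divisorial points are dense and $\Omega$ is connected, so we may assume that $\xi$ and $\xi'$ lie in one chart. They then define divisorial valuations centred at the maximal ideal of $R$. Any two such valuations of a complete local domain are linearly comparable, by the theorem of Izumi and Rees \cite{HS}.
\end{proof}

\subsection{Analyticity of Lelong level sets.}

The next statement is an analogue of Siu's theorem \cite{Siu}. In place of $L^2$ estimates we use a theorem of Murayama \cite[Theorem B]{Mu}, which refines that of Ma and Schwede \cite{MS}. If $I$ is a radical ideal of a regular ring and its minimal primes have height $d$, then its symbolic powers satisfy
\begin{equation}\label{eq:symb}
I^{(n(d+k))}\subset\big(I^{(k+1)}\big)^n\qquad(n\ge1,\ k\ge0).
\end{equation}

Fix $\eps>0$. Let $E(\psi)$ be the set of smooth rigid points $y$ such that
\[
\sup_{B(y,r)}\psi\le\eps\log r+O(1)\qquad(r\to0),
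\]
where $B(y,r)$ is the closed ball in local coordinates.

\begin{theorem}\label{thm:siu}
Let $\psi\in\mathcal P(Z)$ be non-positive and finite at some divisorial point of $\Omega$. Then the points of $E(\psi)\cap\Omega$ and the singular rigid points of $\Omega$ together form the set of rigid points of a nowhere dense closed analytic subset of $\Omega$.
\end{theorem}

\begin{proof}
The supremum is convex in $\log r$. So, for $y\in E(\psi)$, it is at most $\eps\log(r/r_0)$ whenever $r\le r_0$ and $B(y,r_0)$ is a coordinate ball. In particular, $E(\psi)$ is closed in the smooth locus for the metric topology.

\emph{The case of the open unit polydisc.} Let $A=O[[x_1,\dots,x_d]]$, and let $\psi$ be any limit of functions $T^{-1}\log|\fa_T|$ with $\fa_T\subset A$. We show that $E(\psi)$ is Zariski closed among the closed points of $\Spec A[1/p]$, and that $\psi=-\infty$ if $E(\psi)$ is dense.

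Let $S\subset E(\psi)$ be finite, with ideal $I_S\subset A$. Take $\eps'<\eps$ and a small $r$. The Taylor coefficients of order less than $\eps'T$ of an element $\sigma\in\fa_T$ at the points of $S$ are at most $r^{(\eps-\eps')T}e^{o(T)}$. By Hermite interpolation, $\sigma$ is the sum of an element of $I_S^{(\lfloor\eps'T\rfloor)}$ and an element of norm at most $(C_Sr^{\eps-\eps'})^T$. Apply \eqref{eq:symb}, and let $T\to\infty$, $r\to0$ and $\eps'\to\eps$ in this order. We get
\[
\psi\le\frac{\eps}{d+k}\log\big|I_S^{(k+1)}\big|\qquad(k\geq0).
\]

Let $\mathfrak b$ be the intersection of the $I_S^{(k+1)}$ over all $S$. Its elements vanish to order $k+1$ on the Zariski closure of $E(\psi)$. By Chevalley's lemma, for each $e$ there is an $S$ with $I_S^{(k+1)}\subset\mathfrak b+\fm_A^e$. Hence $\psi\le\eps(d+k)^{-1}\log|\mathfrak b|$. If $E(\psi)$ is dense, then $\mathfrak b=0$. In general, for $y$ in the closure, we obtain $\sup_{B(y,r)}\psi\le\eps\frac{k+1}{k+d}\log r$, and we let $k\to\infty$.

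\emph{The general case.} Take a chart with ring $R$. Let $W$ be an irreducible component of the Zariski closure of $E(\psi)$ in $\Spec R[1/p]$. It meets the smooth locus. A system of parameters $(\pi,x_1,\dots,x_d)$ gives a finite map $\varpi\colon\Spec R\to\Spec A$.

Suppose that $\dim W=d$. Choose $\sigma_T\in\fa_T$ of maximal absolute value at a fixed divisorial point. Let $\psi'$ be a limit of $T^{-1}\log|\mathrm{Norm}_{R/A}\,\sigma_T|$. Then $E(\psi')$ contains the images of the points of $E(\psi)$ at which $\varpi$ is \'etale, so $\psi'=-\infty$. But Lemma \ref{lem:harnack} and Izumi's theorem show that $\psi'$ is finite at divisorial points. Thus $e:=\dim W<d$.

We may now choose $\varpi$ to be \'etale at the generic point of $W$ and birational from $W$ onto its image. Indeed, first take $(\pi,x_1,\dots,x_e)$ to be parameters on the closure of $W$. Then modify the $x_i$ by general elements of $\pi R$, so that $x_{e+1}$ becomes a primitive element and the $dx_i$ become a basis.

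Choose $\gamma\in R$ which vanishes on the other components of $\varpi^{-1}\varpi(W)$ but not on $W$. For a large fixed integer $l$, let $\psi'$ be a limit of $T^{-1}\log|\Tr_{R/A}(\gamma^{lT}\fa_T)|$. There is a dense open subset $W'\subset W$ at whose points $y$ the map $\varpi$ is \'etale, $\gamma(y)\neq0$, and $\gamma$ vanishes on the rest of the geometric fibre.

If $y\in W'\cap E(\psi)$, then $\varpi(y)\in E(\psi')$: the contribution of the sheet through $y$ is small because of $\fa_T$, and that of the other sheets because of $\gamma^{lT}$. By the first case, $E(\psi')$ contains all rigid points of $\varpi(W)$. The trace pairing is generically perfect, so $\psi+l\log|\gamma|\le\psi'\circ\varpi$ at divisorial points. Therefore $E(\psi)$ contains the rigid points of $W'$. By metric closedness, it contains all rigid points of $W$ which are smooth in $Z$.

The set in the statement is thus analytic and nowhere dense in every chart.
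\end{proof}

\section{Density of Periodic Points.}

\subsection{Recurrence.}\label{ss:rec}

Let $(U,f,L)$ be an attracting system. Let $Z$ be the normalization of an irreducible closed analytic subset which is stable under an iterate $g$ of $f$. Then $g$ lifts to an open immersion $Z\to Z$. Put $Z_n=g^n(Z)$ and $\Lambda=\bigcap_n Z_n$. Throughout this subsection we assume that \emph{the rigid points of $\Lambda$ are Zariski dense in $Z$}.

Let $\mathfrak c$ be the connected component of the zero fibre of $\beta$ on $\mathfrak Z_0$ whose tube $\Omega$ contains $Z_1$. Since $\mathfrak Z$ is normal, $\Omega$ is connected. It has no boundary, so Section 2 applies.

\begin{proposition}\label{prop:remez}
There exists $C$ such that $\sup_{Z_n}\psi\ge C\sup_{Z_1}\psi$ for all $n\geq1$ and all non-positive $\psi\in\mathcal P(Z)$.
\end{proposition}

\begin{proof}
We may assume that $\sup_{Z_1}\psi$ is finite. Put $\delta_i=\sup_{Z_i}\psi-\sup_{Z_{i+1}}\psi$. Lemma \ref{lem:harnack}, applied to $\psi-\sup_Z\psi$, gives $\delta_0+\dots+\delta_l\le C_l\delta_0$ for each $l$. It suffices to find $l$, independent of $\psi$, such that $\delta_i\le\delta_0/2$ for some $1\le i\le l$. Indeed, repeating the argument for $\psi\circ g^i$ then gives $\sum_i\delta_i\le2C_l\delta_0$.

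Suppose that there is no such $l$. Normalizing and passing to a limit, we find a non-positive $\psi\in\mathcal P(Z)$ with $\sup_{Z_1}\psi=-1$ and $\sup_{Z_n}\psi\le-n/2$ for all $n$.

Equip $Z$ with the distance given by finitely many affinoid embeddings. The quasi-compact domain $Z_1$ contains a ball of fixed radius around each of its points, and $g^{-1}\colon Z_1\to Z$ is Lipschitz. Hence there is $\kappa>0$ such that, for each smooth rigid point $y\in\Lambda$, the set $Z_n$ contains $B(y,c_ye^{-\kappa n})$ for all $n$. Thus $y\in E(\psi)$ for $\eps=1/(2\kappa)$.

By Theorem \ref{thm:siu}, the rigid points of $\Lambda$ lie in a nowhere dense analytic subset of $\Omega$. Its inverse image under $g$ contradicts their density in $Z$.
\end{proof}

\begin{proposition}\label{prop:rec}
Let $s_0$ be a nonzero section of a positive power of $L$ on $Z$. There exists $B$ with the following property. For every $n$ there is a point $y\in Z$ such that $|s_0(g^iy)|\ge e^{-B}$ for at least $n/2$ of the indices $i=1,\dots,n$.
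\end{proposition}

\begin{proof}
In Subsection \ref{ss:MA}, choose $\zeta$ so that its closure contains the image of $\mathfrak c$. Replace $q$ by the power which corresponds to $g$. Put $\omega_n=q^{-n}g^{n*}\omega$, and let $\mu_n$ be $\omega_n^m$, normalized to have mass one. By Definition \ref{def:system} (b), for $i\le n$ the difference $\omega_n-\omega_i$ is numerically equal to $dd^c\varphi$ with $\sup|\varphi|\le Cq^{-i}$.

Scale $s_0$ so that $u=\log|s_0|\le0$, and put $u_B=\max(u,-B)$. We shall find arbitrarily large $B\in\log|K^\times|$ such that
\begin{equation}\label{eq:tight}
\int u_B\circ g^n\,d\mu_n\ge-B/4\qquad\text{for all }n\geq1.
\end{equation}
Lemma \ref{lem:CLN} then gives $\int u_B\circ g^i\,d\mu_n\ge-B/4-C\ge-B/2$ for $1\le i\le n$. Hence $\sum_iu_B(g^iy)\ge-nB/2$ at some point $y$, which proves the proposition.

We prove \eqref{eq:tight} by constructing an auxiliary section. Extend $K$ by variables $a_{ij}$ with the Gauss norm, and put $w_i=\sum_ja_{ij}t_j$ for $1\le i\le m$. Our hypotheses are preserved, and $\{w=s_0=0\}$ has dimension at most $b-1$. Let $\nu$ and $D$ be large integers. The constants below do not depend on $\nu$, $D$, $B$, $n$ or $T$.

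\emph{Step 1: a large space of sections.} Fix $j$ such that $L^j$ is globally generated and has no $H^1$ on $\mathfrak Z_0$. Let $J$ be the ideal of $\mathfrak c$. The support of the module $H^0(\mathfrak Z_0,L^j)$ contains $\zeta$. By the theorem on formal functions, in its Artin--Rees form, the image of this module modulo $J^T$ has dimension at least $cT^b$ for large $T$.

Lifting a basis of this image, we get a free $O$-module $\mathcal S_T\subset H^0(\mathfrak Z,L^j)$ of rank at least $cT^b$, none of whose primitive elements lies in $J^TL^j$. The integral closure of $J^{T+C}$ lies in $J^T$. Consequently, every $s\in\mathcal S_T\setminus\pi^T\mathcal S_T$ satisfies
\begin{equation}\label{eq:lower}
\log|s(\xi)|\ge-CT
\end{equation}
at one of the finitely many Rees valuations $\xi$ of $J$. These are divisorial points of $\Omega$.

\emph{Step 2: the auxiliary section.} Cover $Z_1$ by compact subsets of finitely many charts on which $L$ is trivial, and let $R$ be the ring of one of them. Modulo its $\pi$-power torsion, $R/(w,s_0)$ has dimension at most $b$. So there are an integer $e$ and elements $x_1,\dots,x_{b-1}\in\fm_R$ such that $\pi^eR$ is contained in the sum of $(w,s_0)R$ and a finite $O[[x]]$-module. (This module is zero if $b=0$.) Iterating the inclusion, we see that the image of $\pi^{e(a+\nu)}R$ in
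\[
R\big/\big((w)^\nu+(s_0^a)+\fm_R^{DT}\big)
\]
has length at most $C\nu^ma(DT)^b$.

On the other hand, $\mathcal S_T/\pi^T$ has length at least $cT^{b+1}$. Put $\alpha=c'\nu^{-m}D^{-b}$ with $c'$ small, and $a=\lfloor\alpha T\rfloor$. Comparing lengths, we find $s_T\in\mathcal S_T\setminus\pi^T\mathcal S_T$ such that
\begin{equation}\label{eq:upper}
\log|s_T|\le C(a+\nu)+\max\big(\nu\log|w|,\ au,\ -cDT\big)\quad\text{on }Z_1 .
\end{equation}
With this last constant $c$, let $B$ be the largest element of $\log|K^\times|$ such that $\alpha B\le cD$. Let $\psi$ be a limit of $T^{-1}\log|s_T|$.

\emph{Step 3: a lower bound.} By Lemma \ref{lem:CLN}, the integrals of $\log|s_T|\circ g^n$ against $\mu_n$ and $\mu_0$ differ by a quantity bounded independently of $T$. So $\int\psi\circ g^n\,d\mu_n=\int\psi\circ g^{n-1}\,d(g_*\mu_0)$. The measure $g_*\mu_0$ is supported on a fixed finite set of divisorial points of $\Omega$. Lemma \ref{lem:harnack}, Proposition \ref{prop:remez} and \eqref{eq:lower} now give
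\[
\int\psi\circ g^n\,d\mu_n\ge-C .
\]

\emph{Step 4: an upper bound.} Let $\rho$ be the least element of $\log|K^\times|$ with $\nu\rho\geq aB$. Put $\varphi=\max(\log|w|,-\rho)\circ g^n$. Let $\mu'$ be the normalized measure of the nef form $\omega_n+q^{-n}dd^c\varphi$. (If $m=0$, take $\mu'=\mu_n$.)

On a component where $\varphi>-\rho$, the corresponding line bundle is generated by the $m$ sections $g^{n*}w_i$, so that its $m$-th power has degree zero. Hence $\log|w|\circ g^n\le-\rho$ on the support of $\mu'$. There, \eqref{eq:upper} becomes
\[
\log|s_T|\circ g^n\le C(a+\nu)+a\,u_B\circ g^n .
\]

Next, the integrals of $u_B\circ g^n$ against $\mu'$ and $\mu_n$ are equal. To see this, take a model, defined over the original field, on which $g^n$ and $u_B\circ g^n$ are defined. The generic sections $g^{n*}w_i$ have finitely many common zeros in its fibre over $\zeta$. The components on which $\varphi\neq0$ map to these points, so $dd^c(u_B\circ g^n)$ is trivial on them. The formula in the proof of Lemma \ref{lem:CLN} gives the equality.

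Finally, the integrals of $\log|s_T|\circ g^n$ against $\mu'$ and $\mu_n$ differ by at most $2mj\rho$, by Lemma \ref{lem:CLN}. Divide by $T$ and use Step 3. We obtain
\[
\int u_B\circ g^n\,d\mu_n\ge-\frac C\alpha-C-\frac{2mj}{\nu}B .
\]
Here $1/\alpha\le CB/D$. Choosing first $\nu$ and then $D$ large gives \eqref{eq:tight}.
\end{proof}

\subsection{Operators without traces.}

In the rest of this section, $K$ is finite over $\mathbb Q_p$. We use the trace of a compact operator on a Banach space \cite{Se}. A \emph{word} is a non-empty product of operators from a given set. The first lemma adapts an argument of Shulman and Turovskii \cite{ST}.

\begin{lemma}\label{lem:jsr}
Let $\Sigma$ be a compact set of compact operators on a Banach space $V$, all of whose words have trace zero. Let $M_l$ be the largest norm of a word of length $l$. Then $\rho(V):=\lim M_l^{1/l}$ is zero.
\end{lemma}

\begin{proof}
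Suppose that $\rho=\rho(V)>0$. For a closed invariant subspace $V'$, we have $\rho=\max(\rho(V'),\rho(V/V'))$. The image of the unit ball under $\Sigma$ is relatively compact, and $\rho=\inf M_l^{1/l}$. It follows that the condition $\rho(V')=\rho$ passes to intersections of chains, and that $\rho(V/V')=\rho$ passes to closed unions of chains. Take a minimal such subspace, and then a minimal such quotient of it. We may thus assume that $V$ has no non-trivial closed invariant subspace.

Choose $k$ with $\|\bigwedge^kS\|\le(\rho/2)^k$ for all $S\in\Sigma$. For infinitely many $l$ we have $M_{l-2}\le(2/\rho)^2M_l$. For these $l$, rescale a word of length $l$ and norm $M_l$ to have norm in $(|\pi|,1]$. The resulting operators have the form $SAS'$, with $S,S'\in\Sigma$ and $A$ bounded. They therefore have a limit point $P\ne0$. Since $M_l\ge\rho^l$, we have $\bigwedge^kP=0$, so $P$ has finite rank.

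Take $v\neq0$ in the image of $P$, and let $\mathcal A$ be the unital algebra generated by $\Sigma$. Then $\mathcal Av$ is dense, so $PAv=v$ for some $A\in\mathcal A$. But $PA$ has finite rank, and all its powers have trace zero. This is impossible in characteristic zero.
\end{proof}

For a complex of Banach spaces, let $\overline H{}^i$ denote the cocycles modulo the closure of the coboundaries.

\begin{lemma}\label{lem:qis}
Let $V^\bullet$ be a bounded complex of Banach spaces. Let $S_j\to0$ be compact endomorphisms of $V^\bullet$ whose words have trace zero on every $\overline H{}^i$. Let $(B_j)$ be a bounded family of operators on a Banach space $W$. Then $1-\sum_jS_j\otimes B_j$ is a quasi-isomorphism of $V^\bullet\hot W$.
\end{lemma}

\begin{proof}
Rescale so that $\|S_j\|,\|B_j\|\le1$. The map becomes $1-\lambda S$, where $S=\sum S_j\otimes B_j$ and $\lambda\in K$. Fix $\theta<\min(1,|\lambda|^{-2})$. By Lemma \ref{lem:jsr}, for some $l$ all words of length $l-1$ have norm less than $\theta^l$ on the $\overline H{}^i$.

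If $\|z\|\le1$ and $dz\to0$, then $S_jz$ accumulates only on a compact set of cocycles of norm at most one. Hence there is $\delta>0$ such that, for each word $w$ of length $l$ and each cochain $z$, we can write $wz=dy+z'$ with
\[
\|y\|\le\delta^{-1}\|z\|,\qquad \|z'\|\le\|z\|,\qquad\|z'\|\le\max(\theta^l\|z\|,\delta^{-1}\|dz\|).
\]
We take $y=0$ if $\|dz\|\geq\delta\|z\|$, and also if $\|w\|\le\theta^l$, which holds for all but finitely many $w$.

Expanding in an orthonormal basis of $W$ (for an equivalent norm), we get the same statement for $S^l$. By iteration, $S^{ln}z=dy+z'$ with
\begin{equation}\label{eq:QN}
\|y\|\le\delta^{-1}\|z\|,\qquad\|z'\|\le\max(\theta^{ln}\|z\|,\delta^{-1}\|dz\|).
\end{equation}

Now let $(z,v)$ be a cocycle of norm at most one in the cone of $1-\lambda S$, so that $dz=0$ and $dv=(1-\lambda S)z$. By \eqref{eq:QN}, $S^{ln}(z,v)$ is cohomologous to a cocycle $(z',v')$ with $\|z'\|\le\theta^{ln}$ and $\|v'\|\le C$. Then $\|dv'\|\le C\theta^{ln}$. Applying \eqref{eq:QN} to $v'$, we see that $S^{2ln}(z,v)$ is cohomologous to a cocycle of norm at most $C\theta^{ln}$.

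The map $\lambda S$ is homotopic to the identity on the cone. Fix $n$ large. Every cocycle of the cone is then the sum of a cocycle of at most half its norm and the coboundary of a cochain of comparable norm. Summing the resulting series shows that the cone is acyclic.
\end{proof}

\subsection{The density theorem.}

\begin{theorem}\label{thm:density}
Let $(U,f,L)$ be a nondegenerate attracting system over a finite extension $K$ of $\mathbb Q_p$. Let $K'/K$ be a complete discretely valued extension, and let $x_n\in U(K')$, $n\in\mathbb Z$, satisfy $f(x_n)=x_{n+1}$. Let $Y$ be the smallest closed analytic subset of $U$ containing all the $x_n$. Then the periodic points of $f$ in $Y$ are Zariski dense in $Y$.
\end{theorem}

\begin{proof}
We have $f(Y)\subset Y$. Let $I\subset\sO_Y$ be the ideal of the Zariski closure of the periodic points. If the theorem fails, there is $s_0\in H^0(Y,I\otimes L^e)$ which is nonzero at some $x_n$.

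\emph{Step 1: orbits away from $s_0=0$.} Consider the Zariski closure of the $x_n$ in $U_{K'}$. The map $f$ sends each irreducible component into a component. Each component contains an $x_n$ lying on no other, so every component is reached. Thus $f$ permutes the components.

If $x_n$ lies on only one component, then so do all its predecessors. Hence each component satisfies the hypotheses of Subsection \ref{ss:rec}. By Proposition \ref{prop:rec}, there are $B$, $c$ and arbitrarily long finite $f$-orbits in $Y$, of which a proportion at least $c$ lies in
\[
Y_B=\{|s_0|\ge e^{-B}\}.
\]
Fix a sequence of such orbits whose lengths tend to infinity. Choose for each of them a complete field over which its points are rational. Let $\mathcal Y$ be the disjoint union of these finite sequences of points.

\emph{Step 2: vanishing of traces.} By Definition \ref{def:system} (a), there are finitely many affinoids $V_i\Subset U_i$ in $Y$ such that the $V_i$ cover $f(Y)$. Let $\check C$ be the \v Cech complex of a finite affinoid covering which includes the $U_i$. Let $\check C'$ be that of a common refinement of this covering and of $\{f^{-1}V_i\}$. The refinement map $\iota\colon\check C\to\check C'$ is a homotopy equivalence, because acyclic complexes of Banach spaces over $K$ split. Pullback by $f$ gives a compact map $\check C(\mathcal F)\to\check C'(f^*\mathcal F)$.

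A section $\gamma\in H^0(N_n^k)$ is a map $f^{n*}L^{-k}\to L^{-k}$. It therefore defines a compact operator $\Phi_\gamma$ on $\overline H{}^i(Y,L^{-k})$. Fix $i$, and let $\tau_k(\gamma)$ be its trace. Cyclic invariance of the trace gives
\begin{equation}\label{eq:cyc}
\tau_k(t_j\gamma)=\tau_{k+1}(f^{n*}t_j\cdot\gamma)\qquad\text{for }\gamma\in H^0(N_n^k\otimes L^{-1}).
\end{equation}
Hence $\tau_{k+1}$ vanishes on the multiples of the minors $t_jf^{n*}t_{j'}-t_{j'}f^{n*}t_j$. These minors define the fixed scheme of $f^n$. This scheme is reduced, so its ideal contains $I$. By Lemma \ref{lem:ample} (i), $\tau_k$ vanishes on $H^0(I\otimes N_n^k)$ for $k$ large in terms of $n$.

By \eqref{eq:cyc}, Lemma \ref{lem:ample} (ii) and descending induction, $\tau_k$ vanishes on $\sum_jt_jH^0(I\otimes N_n^k\otimes L^{-1})$ for all $k$. There is $k_0$ such that, for $n=1$ and $k\ge k_0$, this space is all of $H^0(I\otimes N^k)$. Moreover, $\Phi_\gamma\Phi_{\gamma'}=\Phi_{\gamma f^*\gamma'}$ for $\gamma\in H^0(N^k)$. We conclude:
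\begin{itemize}
\item[$(*)$] For $k\geq k_0$, a word in the operators $\Phi_\gamma$, $\gamma\in H^0(N^k)$, has trace zero on every $\overline H{}^i(Y,L^{-k})$ as soon as one of its letters comes from $H^0(I\otimes N^k)$.
\end{itemize}

\emph{Step 3: Koszul complexes along the orbits.} Let $P$ be the pullback to $Y\times Y$ of Beilinson's Koszul resolution of the diagonal of $\mathbb P^h$. Its terms are $P^{-a}=L^{-a}\boxtimes\Omega^a_{\mathbb P^h}(a)$, and $\mathcal H^0(P)$ is the structure sheaf of the diagonal of $Y$.

The chain maps $(f\times f)^*P\to P$ form a coherent sheaf. Since $f\times f$ preserves the diagonal, there is locally such a map which is the identity in degree zero. For a large $k\geq k_0$, we thus obtain two finite sets $\Gamma_0,\Gamma_1$ of chain maps
\[
(f\times f)^*P\to P\otimes(N\boxtimes N)^k
\]
with the following properties. The maps in $\Gamma_1$ have all their entries in $\mathrm{pr}_1^*I$. For each $y\in Y$, some map in $\Gamma_0$ has degree zero component of absolute value at least $c$ at $(y,y)$. The same holds for $\Gamma_1$ if $y\in Y_B$.

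For each $y\in\mathcal Y$ choose such a map. If $y\in Y_B$, take it in $\Gamma_1$ and multiply it by a large scalar $\lambda$. Otherwise, take it in $\Gamma_0$ and multiply it by a small scalar $\epsilon$. At the last point of each orbit, use the zero map. Restrict to $Y\times\{y\}$, and trivialize the fibre $N_y^k$ by a vector whose norm is bounded above and below. We get maps
\[
f^*(P_{f(y)}\otimes L^{-k})\to P_y\otimes L^{-k}.
\]

Let $\mathcal C$ be the completed direct sum over $\mathcal Y$ of the total complexes $\check C(P_y\otimes L^{-k})$, and define $\mathcal C'$ similarly from $\check C'$. The maps above give $\Phi\colon\mathcal C\to\mathcal C'$. We claim that $\iota-\Phi$ is a quasi-isomorphism for all $\lambda$, once $\epsilon$ is small.

Filter by the Koszul degree. A graded piece is $\check C(L^{-k-a})\hot W$ for a Banach space $W$. Expand the entries of our chain maps by the K\"unneth formula for $H^0$. On this piece, $\iota-\Phi$ is homotopic to $\iota(1-\epsilon S_0-\lambda S_1)$. Each of $S_0$ and $S_1$ has the form $\sum_j\Phi_{\gamma_j}\otimes B_j$, with $\gamma_j\to0$, with the $B_j$ bounded, and with the $\Phi_{\gamma_j}$ realized as compact chain maps. For $S_1$, the $\gamma_j$ lie in $H^0(I\otimes N^{k+a})$.

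For small $\epsilon$, the operator $1-\epsilon S_0$ is invertible, and $\sum_l(\epsilon S_0)^l\lambda S_1$ satisfies the hypotheses of Lemma \ref{lem:qis} by $(*)$. This proves the claim.

\emph{Step 4: conclusion.} Let $\mathcal E$ be the completed direct sum over $\mathcal Y$ of the fibres $L_y^{-k}$. Evaluation gives a map $H^0(\mathcal C)\to\mathcal E$. It is surjective: on $\mathbb P^h$ the Koszul complex resolves $y$ integrally, and this supplies cocycles of uniformly bounded norm.

The map $\Phi$ induces on $\mathcal E$ a weighted shift $(\sigma v)_y=a_yv_{f(y)}$. By Step 3, $1-\sigma$ is surjective. It is injective because $\sigma$ is nilpotent on each orbit. So it has a bounded inverse, and the products of the $a_y$ along the orbits, last points omitted, are bounded. But $|a_y|\ge c|\lambda|$ on $Y_B$, and $|a_y|\ge c|\epsilon|$ elsewhere. For large $\lambda$ this contradicts Step 1.
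\end{proof}

\section{Moduli of Isocrystals.}

\subsection{Isocrystals and lattices.}

From now on $O=W(\Fq)$, and $X$ is a smooth projective geometrically connected variety over $\Fq$ with a very ample bundle $\sO(1)$. We consider finitely presented crystals with coefficients in $O$-algebras. On an affine open subset, they are modules with a quasi-nilpotent integrable connection on a smooth lift \cite{BO}.

An \emph{isocrystal over $K'$} is a crystal with coefficients in the integers of $K'$, taken up to isogeny. A torsion-free crystal representing it is a \emph{lattice}. We enlarge $K'$ by finite extensions without comment, and ``simple'' means absolutely simple.

Let $F$ be the $q$-Frobenius of $X$. The functor $F^*$ is linear over the coefficients. An isocrystal $E$ over a finite extension of $K$ is \emph{periodic} if $F^{n*}E\simeq E$ for some $n\geq 1$. We use the following known facts.

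(I) Convergent isocrystals form a full subcategory which is stable under subquotients. Their rigid and crystalline cohomology agree. The functor $F^*$ is an autoequivalence of this subcategory and induces bijections on cohomology \cite{Og1,Og2,ES}.

(II) The functor $F^*$ is fully faithful on isocrystals, and its essential image is stable under subobjects. This follows from Berthelot's Frobenius descent \cite{Be}, which identifies the image with the isocrystals admitting a quasi-nilpotent lattice of level $\log_pq$.

(III) A periodic isocrystal of rank one has finite order \cite[Lemma 6.1]{Ab1}. A simple periodic isocrystal underlies an $F$-isocrystal over a finite field which is pure of weight zero \cite{Ab2,AE}. Its cohomology is pure \cite{AC} and satisfies the hard Lefschetz theorem \cite{Ca}.

\begin{lemma}\label{lem:ff}
If $d=\dim X\ge2$ and $H\subset X$ is a smooth ample divisor, then restriction of isocrystals to $H$ is fully faithful.
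\end{lemma}

\begin{proof}
For a lattice $E$, let $\mathcal K_n(E)$ be the log crystalline cohomology of $E(nH)$ on $(X,H)$. The fibre of $R\Gamma(X,E)\to R\Gamma(H,E)$ is $\mathcal K_{-1}(E)$. For $n\ne0$, the cone of $\mathcal K_{n-1}\to\mathcal K_n$ is killed by a power of $n$, because locally the residue acts on it by $-n$ and is homotopic to zero. It thus suffices to show that $\mathcal K_{-n}(E)[1/p]$ vanishes in degrees less than $d$ for $n\gg0$.

This complex is dual to $\mathcal K_{n-1}(E^\vee)[1/p][2d]$. Indeed, the cup product with the derived dual of $E$ is perfect modulo $\pi$ by Serre duality. By Serre vanishing modulo $\pi$, the complex $\mathcal K_{n-1}(E^\vee)$ vanishes in degrees greater than $d$ for $n\gg0$.
\end{proof}

\begin{lemma}\label{lem:langton}
A simple convergent isocrystal $E$ of rank $r$ has a lattice whose reduction is a Gieseker semistable connection with the Hilbert polynomial of $\sO_X^r$.
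\end{lemma}

\begin{proof}
The class of the reduction of a lattice in $K_0$ depends only on $E$. The functor $F^*$ multiplies the degree of $\mathrm{ch}_i$ by $q^i$. These degrees have bounded denominators, so they vanish for $i>0$ by (I). This gives the Hilbert polynomial.

For semistability we follow Langton's argument \cite[2.B]{HL}. A reflexive lattice has torsion-free reduction. Among the lattices $\mathcal E$ with torsion-free reduction, choose one for which the maximal destabilizing subconnection $B\subset\overline{\mathcal E}$ has the least reduced Hilbert polynomial, and then the least rank. This is possible by Langer's boundedness theorem (see \cite{La1}) and Grothendieck's lemma.

Suppose that $G=\overline{\mathcal E}/B$ is nonzero, and put $\mathcal E_1=\ker(\mathcal E\to G)$. There is an exact sequence $0\to G\to\overline{\mathcal E}_1\to B\to0$. By minimality, the maximal destabilizing subconnection of $\overline{\mathcal E}_1$ maps isomorphically onto $B$. Repeating the construction gives lattices $\mathcal E_n$ such that $\mathcal E/\mathcal E_n$ is flat modulo $\pi^n$ with reduction $G$. The limit is a proper nonzero quotient of $E$, a contradiction.
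\end{proof}

\subsection{Isocrystals on a curve.}

Let $C$ be a smooth projective geometrically connected curve over $\Fq$ with a rational point $o$. Lift both to $O$, and call the lifted curve $\mathcal C$.

Let $M=Q/\!/G$ be the moduli space of semistable connections of rank $r$ and degree zero on $\mathcal C$ \cite{Si2,La1}. Here $G$ is a general linear group, and we replace the parameter scheme $Q$ by its $O$-flat part. Fix a multiple $\vartheta$ of $o$ with $\chi(\sO(\vartheta))=0$. A power of $\lambda(E)=\det R\Gamma(E(\vartheta))^{-1}$ descends to the ample bundle $L$ given by the GIT construction. Fix a corresponding embedding of $M$ in a projective space.

The locus $\Nil\subset M_{\Fq}$ of nilpotent $p$-curvature is proper \cite{La2}. It is the zero set of finitely many functions $\beta_i$ on $M_{\Fq}$, which are powers of the coefficients of the characteristic polynomial of the $p$-curvature. Let $\widehat M$ be the completion of $M$ along $\Nil$, and let $\cT_r$ be its generic fibre. By Langton's theorem \cite{La1}, and because $Q\to M$ is universally submersive, the $\overline{K'}$-points of $\cT_r$ are the classes of semisimple isocrystals of rank $r$ on $C$. We write $[E]$ for the class of the semisimplification of $E$.

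\begin{lemma}\label{lem:graph}
Let $A$ be a noetherian flat $O$-algebra with $p$ in its Jacobson radical. Let $\mathcal E$ be a coherent module with connection on $\mathcal C_A$. Assume that it is locally free of rank $r$ over $A[1/p]$ and at the generic point of every fibre. Let $\Gamma$ be the closure, in projective space over $A$, of the graph of $\Spec A[1/p]\to M$. Then $\Gamma$ maps to $M$. A point of $\Gamma_{\Fq}$ maps to $\Nil$ if and only if the corresponding fibre of $\mathcal E$ has generically nilpotent $p$-curvature.
\end{lemma}

\begin{proof}
Dominating the local ring of the point, we may replace $A$ by a complete discrete valuation ring of mixed characteristic. Langton's theorem gives a semistable lattice, and hence a point of $M(A)$. At the generic point of the special fibre, the reductions of two lattices have the same Jordan--H\"older factors. So nilpotence does not depend on the lattice.
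\end{proof}

\begin{proposition}\label{prop:curve}
There is a morphism $f\colon\cT_r\to\cT_r$ with $f[E]=[F^*E]$. After $L$ is replaced by a power, there is a quasi-compact domain $U\supset f(\cT_r)$ such that $(U,f,L)$ is a nondegenerate attracting system.
\end{proposition}

\begin{proof}
The existence of $f$, its \'etaleness and the nondegeneracy are due to Abe and Yu \cite[Theorems 6.2.1, 6.4.4, 7.1.1 and \S7.3]{AY}. We construct $f$ in a way which also gives the conditions of Definition \ref{def:system}.

Let $\widehat Q$ be the completion of $Q$ along the inverse image of $\Nil$. The universal connection $E$ is a crystal over $\widehat Q$, so $F^*E$ is defined. Modulo $p$, the projection formula gives $\lambda(F^*E)=\det R\Gamma(E\otimes F_*\sO(\vartheta))^{-1}$. The class $[F_*\sO(\vartheta)]-q[\sO(\vartheta)]$ in $K_0(C)$ has rank and Euler characteristic zero. It is therefore torsion, as $\Fq$ is finite. Hence a power $\mathcal L_0$ of $\lambda(F^*E)\otimes\lambda(E)^{-q}$ is equivariantly trivial modulo $p$.

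Let $\Spec A\subset Q$ be the inverse image of an affine open subset of $M$. By van der Kallen's theorem \cite{vdK}, each $H^i(G,A)$ is a finite $A^G$-module. So these groups commute with completion, and $H^1$ is killed by a power of $p$.

Lift the trivialization of $\mathcal L_0$ to $\widehat A$. The logarithm identifies the obstruction to making its $p$-th power invariant with a class in the completed $H^1$. Thus a further power of $\mathcal L_0$ has invariant local generators which lift the given trivialization. Their ratios lie in $1+p\widehat A^G$. This power therefore descends to a line bundle $L_0$ on $\widehat M$ which is trivial modulo $p$.

The family $F^*E$ gives maps $\Spec\widehat A[1/p]\to M$. Once $L$ is replaced by a suitable power, the coordinates pull back to invariant sections of $L^q\otimes L_0$. They descend, and define $f$ together with an isomorphism $f^*L\simeq L^q\otimes L_0$.

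The $p$-curvature of $F^*E$ vanishes. By Lemma \ref{lem:graph}, the $\beta_i$ pull back to nilpotent functions on the graph closures modulo $p$. Replacing them by powers, we get $|\tilde\beta_i|\le|p|$ on $f(\cT_r)$ for local lifts $\tilde\beta_i$. Define $\mathfrak U$ by adjoining the functions $\tilde\beta_i^p/p$ to the $p$-adic completion of $M$. Modulo $p$ these functions do not depend on the lifts. They define a proper map from $\mathfrak U_0$ to an affine space, and they have absolute value less than one on $f(\cT_r)$. This gives (a) and (b).

The map $f$ is \'etale, and it is injective on $\overline K$-points by (II). So it is an open immersion.

We recall the reason for nondegeneracy. At a periodic point $[E]$, pass to an iterate which fixes the simple summands, and make them pure of weight zero. By Luna's slice theorem, the cotangent space is a subquotient of a finite extension of spaces $\mathrm{Sym}^jH^1(C,\mathcal End\,E)^\vee$ with $j\ge1$. These have nonzero weight, so $1$ is not an eigenvalue.
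\end{proof}

\subsection{Restriction to a curve.}

We return to $X$, which need not lift. Let $\fM_r$ be the stack over $\Spf O$ of flat families of crystals on $X$ whose geometric fibres are Gieseker semistable connections with the Hilbert polynomial of $\sO_X^r$. The characteristic polynomial of the $p$-curvature takes values in
\[
\mathcal B_X=\bigoplus_{1\le i\le r}H^0(X,\mathrm{Sym}^iF_{\rm abs}^*\Omega^1_X).
\]
Let $b_1,\dots,b_s$ be its coordinates. They are functions modulo $p$.

\begin{lemma}
The stack $\fM_r$ is a noetherian formal algebraic stack. On a smooth chart, $p$ and lifts of the $b_i$ generate an ideal of definition. Its reduction is a quotient $[Q'/G']$, where $G'$ is a general linear group and $Q'\to Q'/\!/G'$ is affine with proper target.
\end{lemma}

\begin{proof}
Modulo $p$, the stack is the completion of the stack of semistable connections along $b=0$. The last assertion is therefore Langer's theorem on the existence of the moduli space and the properness of $b$ \cite{La2}.

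If $p^j=0$, then $\tilde b_i^{p^j}$ does not depend on the lift $\tilde b_i$. Let $\fM^{(j)}$ be the substack defined by $p^j=\tilde b_i^{p^j}=0$. We check that it is algebraic by Artin's criterion, in the form of \cite[Theorem A]{Ha}. It is a stack, it preserves limits and it is homogeneous, since this is true of flat finitely presented modules with connection on smooth affine lifts. It remains to give a coherent deformation and obstruction theory, and to prove effectivity.

Use the divided power envelope of a projective embedding of $X$. Crystals are then modules over a sheaf of flat algebras, generated by the envelope and the ambient vector fields. For a family $E$ over a noetherian ring $R$, put $P=R\mathrm{Hom}(E,E)$. By the Spencer resolution, and because $E$ is perfect over the structure sheaf, we have $R\mathrm{Hom}(E,E\otimes I)=P\otimes^LI$ for every $R$-module $I$. Modulo $p$, the complex $P$ is the de Rham cohomology of a perfect complex. Hence $P$ is perfect.

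For a square-zero extension with ideal $I$, the automorphisms and deformations are thus given by $H^0(P\otimes^LI)$ and $H^1(P\otimes^LI)$. The obstruction lies in $H^2(P\otimes^LI)\oplus I^s$. Its second component consists of the $\tilde b_i^{p^j}$, which do not depend on the deformation. These are coherent functors of $I$.

Effectivity over a complete local ring $(R,\fm)$ holds for $R/p$. It passes through the successive square-zero ideals $I=p^iR/p^{i+1}R$. Indeed, by the Artin--Rees lemma, the groups $H^*(P\otimes^LI)$ are the limits of the corresponding groups of finite length for the artinian quotients.

Finally, $\fM_r=\varinjlim\fM^{(j)}$, and smooth affine charts lift through nilpotent thickenings.
\end{proof}

Fix $r$. By boundedness, there is $e$ such that every geometric point of $\fM_{r'}$, $r'\le r$, is locally free outside a divisor in $|\sO(e)|$. Enlarging $\Fq$, cut $X$ successively by smooth hypersurfaces of large degree, down to a curve $C$ with a rational point.

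We can arrange that $H^0(X,\sO(e))\to H^0(C,\sO(e))$ and $\mathcal B_X\to\mathcal B_C$ are injective. Indeed, for a hypersurface $H$ of large degree $l$, the bundles $\sO(e-l)$, $\mathrm{Sym}^iF_{\rm abs}^*\Omega^1_X(-l)$ and $\mathrm{Sym}^{i-1}F_{\rm abs}^*\Omega^1_X(-pl)|_H$ have no sections. We keep this curve from now on.

\begin{proposition}\label{prop:closed}
Let $r'\le r$, and let $\mathfrak Y\subset\fM_{r'}$ be a closed formal substack. There is a closed analytic subset $\operatorname{res}(\mathfrak Y)\subset\cT_{r'}$ with the following property. For every $K'$, its $\overline{K'}$-points are exactly the classes $[E|_C]$, where $E$ is a point of $\mathfrak Y$ with values in the integers of a finite extension of $K'$.
\end{proposition}

\begin{proof}
We may assume that $\mathfrak Y$ is flat over $O$. On a chart $\Spf A$, the restriction of the family to $C$ algebraizes to a module with connection on $\mathcal C_A$. It satisfies the hypotheses of Lemma \ref{lem:graph}, by the choice of $e$.

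The graph closures commute with flat base change. Their completions therefore glue to a projective modification $\mathfrak Y'\to\mathfrak Y$, with a morphism $\mathfrak Y'\to\widehat M$. This morphism is adic, by Lemma \ref{lem:graph} and the injectivity of $\mathcal B_X\to\mathcal B_C$.

Let $\Spf R\subset\widehat M$ be an affine open subset, with ideal of definition $(a_1,\dots,a_l)$. Let $\mathcal K$ be the cohomology complex of the structure sheaf on its inverse image. The stack $\mathfrak Y'_{\rm red}$ is projective over $[Q'/G']\times\Nil$. By \cite{vdK} and the properness of $Q'/\!/G'$, its coherent sheaves have coherent higher direct images on $\Nil$. Hence the Koszul complex of $(a_1,\dots,a_l)$ on $\mathcal K$ has finite cohomology modules.

The complex $\mathcal K$ is derived complete. Removing the $a_i$ one at a time and using Nakayama's lemma, we see that each $H^i(\mathcal K)$ is a finite $R$-module. Its formation therefore commutes with localization on $\widehat M$ and with extension of the coefficients. Define $\operatorname{res}(\mathfrak Y)$ to be the support of $H^0(\mathcal K)$ in $\cT_{r'}$.

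This set contains all the classes $[E|_C]$, since evaluation at $E$ is a ring homomorphism on $H^0(\mathcal K)$. Conversely, extend the coefficients and let $y$ be a rational point with no rigid point of $\mathfrak Y'$ above it. The Koszul complex on $\sO_{\mathfrak Y'}$ of generators of the ideal of $y$ then has cohomology killed by a power of $p$. So the corresponding Koszul complex on $\mathcal K[1/p]$ is acyclic. By Nakayama's lemma, $y$ is not in the support of $H^0(\mathcal K)$.
\end{proof}

\section{Hard Lefschetz Theorem.}

\subsection{Simplicity on the curve.}

For periodic objects, the argument with rank one subobjects in the next proof is that of Abe and Esnault \cite{AE}. For Lefschetz theorems in the presence of a Frobenius structure, see also \cite[Theorem 4.4.3]{DA}.

\begin{proposition}\label{prop:simple}
If $E$ is a simple convergent isocrystal of rank $r$ on $X$, then $E|_C$ is simple.
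\end{proposition}

\begin{proof}
Let $G_1,\dots,G_l$ be the simple constituents of $E|_C$, of ranks $r_j$, where $G_1$ is a subobject. They are convergent, so the point $x=([G_j])_j$ of $\prod\cT_{r_j}$ has a two-sided orbit. By Lemma \ref{lem:langton}, this orbit lies in the closed analytic set
\[
Y=\big\{(y_j)\ \big|\ \textstyle\bigoplus_j y_j\in\operatorname{res}(\fM_r)\big\}.
\]

Let $(y_j)\in Y$ be periodic, with all the $y_j$ simple. Choose an isocrystal $E'$ on $X$ with $[E'|_C]=\bigoplus y_j$. Let $G\subset E'|_C$ be a simple subobject, of rank $a$. It is periodic, so $(\det G)^n$ is trivial for some $n\geq1$, by (III). By Lemma \ref{lem:ff}, the corresponding section of $(\bigwedge^aE')^{\otimes n}|_C$ extends to $X$. The Tannakian monodromy group of $E'$ at $o$ fixes this tensor, and hence preserves the fibre of $G$. So $G$ extends to a subobject of $E'$.

Passing to the quotient and repeating, we see that each $y_j$ extends to a simple isocrystal on $X$. The extension is periodic by Lemma \ref{lem:ff}, and hence convergent. By Lemma \ref{lem:langton}, $y_j\in\operatorname{res}(\fM_{r_j})$.

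Thus all periodic points of $Y$ lie in the union of $\prod\operatorname{res}(\fM_{r_j})$ and the closed set where some $y_j$ is not simple. By Theorem \ref{thm:density} and Proposition \ref{prop:curve}, so does $x$. Therefore $G_1$ extends to $X$. By Lemma \ref{lem:ff}, the extension has a nonzero map to $E$. This forces $r_1=r$.
\end{proof}

\subsection{Comparison with pure isocrystals.}

Let $\eta=c_1(\sO(1))\in H^2(X/O)$.

\begin{theorem}\label{thm:main}
Let $E$ be a simple convergent isocrystal on $X$, with coefficients in a finite extension of $W(k)[1/p]$ for a perfect field $k\supset\Fq$. There is a simple periodic isocrystal $E'$ of the same rank such that, for all $i,j\geq0$, the maps
\[
\eta^i\colon H^j(X,E)\to H^{j+2i}(X,E)\quad\text{and}\quad\eta^i\colon H^j(X,E')\to H^{j+2i}(X,E')
\]
have the same rank. In particular, $E$ and $E'$ have the same Betti numbers.
\end{theorem}

\begin{proof}
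Let $r$ be the rank of $E$. Let $h(E)$ be the finite list of the dimensions of the cohomology groups of $R\Gamma(X,E)$ and of the cones of $\eta^i$ on it, for $1\le i\le\dim X$. This list determines the ranks in question, by the long exact sequences.

In a flat family these complexes are perfect and commute with base change. So there is a closed substack $\mathfrak Y\subset\fM_r$ defined by the termwise inequality $h\ge h(E)$. There is also a closed substack $\mathfrak Y^+\subset\mathfrak Y$ on which at least one inequality is strict. Let $Y^+\subset\cT_r$ be the union of $\operatorname{res}(\mathfrak Y^+)$ and the non-simple locus.

By (I) and the relation $F^*\eta=q\eta$, we have $h(F^{n*}E)=h(E)$ for all $n\in\mathbb Z$. By Lemma \ref{lem:langton}, the two-sided orbit of $x=[E|_C]$ therefore lies in $\operatorname{res}(\mathfrak Y)$. By Proposition \ref{prop:simple} and Lemma \ref{lem:ff}, the point $x$ is simple, and $E$ is the only isocrystal on $X$ which restricts to it. Hence $x\notin Y^+$.

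Theorem \ref{thm:density} now gives a periodic point in $\operatorname{res}(\mathfrak Y)\setminus Y^+$. By Proposition \ref{prop:closed}, it equals $[E'|_C]$ for an isocrystal $E'$ over a finite extension of $K$ with $h(E')=h(E)$. Since $E'|_C$ is simple and periodic, so is $E'$, by Lemma \ref{lem:ff}.
\end{proof}

\begin{corollary}\label{cor:HL}
Let $X$ be a smooth projective variety of dimension $d$ over $\Fq$, let $\eta$ be the class of an ample line bundle, and let $k\supset\Fq$ be a perfect field. For every semisimple convergent isocrystal $E$ on $X_k$ and every $i\ge0$, the map
\[
\eta^i\colon H^{d-i}(X_k,E)\to H^{d+i}(X_k,E)
\]
is an isomorphism.
\end{corollary}

\begin{proof}
An isocrystal on $X_k$ is an isocrystal on $X$ with coefficients in $W(k)[1/p]$. After finite extensions, we may assume that $X$ is geometrically connected and that $E$ is absolutely simple. We may also replace $\eta$ by a multiple. The assertion then follows from Theorem \ref{thm:main} and (III).
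\end{proof}

\subsection{An application to deformations.}

\begin{corollary}
In the situation of Corollary \ref{cor:HL}, with $d\geq1$, the space $H^1(X_k,\mathcal End\,E)$ of first order deformations of $E$ is symplectic for the pairing $\int_X\eta^{d-1}\Tr(\alpha\cup\alpha')$. In particular, its dimension is even.
\end{corollary}

\begin{proof}
The isocrystal $\mathcal End\,E$ is semisimple, because the category is Tannakian in characteristic zero. The pairing is alternating. It is nondegenerate by Poincar\'e duality and Corollary \ref{cor:HL}.
\end{proof}

\end{document}
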